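\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dive}{div}

\title{The Hardy--Dirac Inequality for General Charge Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional Dirac operator with the Coulomb potential of an arbitrary nonnegative charge distribution. We prove that the Hardy--Dirac inequality for a unit point charge holds, with the same constant, for every distribution of total charge one. Hence the lowest eigenvalue is positive whenever the total charge is less than one. This confirms a conjecture of Esteban, Lewin and S\'er\'e on the critical charge, which was known to lie between $0.906$ and $1$. We also prove that the point charge minimizes the lowest eigenvalue if the total charge is in $[0.997,1)$. Finally, for distributions smeared at a small scale $h$, the least charge that brings this eigenvalue to zero exceeds one by $\pi^2/(8|\log h|^2)$ to leading order.
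\end{abstract}

\maketitle

\section{Introduction}

In \cite{DES}, Dolbeault, Esteban and S\'er\'e found a relativistic counterpart of Hardy's inequality. It states that
\begin{equation}\label{e:DES}
\int_{\R^3}\frac{|\sigma\cdot\nabla u|^2}{1+|x|^{-1}}\,dx+\int_{\R^3}|u|^2\,dx\ge\int_{\R^3}\frac{|u|^2}{|x|}\,dx
\end{equation}
for all $u\in C_c^\infty(\R^3,\C^2)$, where $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices. The inequality is sharp, and a direct proof was given in \cite{DELV}. It expresses the stability of an electron in the field of a point nucleus. Indeed, if $D_0=-i\alpha\cdot\nabla+\beta$ is the free Dirac operator, the lowest eigenvalue of $D_0-\nu/|x|$ in the gap $(-1,1)$ is $\sqrt{1-\nu^2}$. It stays positive up to $\nu=1$, which corresponds to an atomic number of about $137$.

To describe molecules and extended nuclei, one replaces $|x|^{-1}$ with
\[
V_\mu(x)=\int_{\R^3}\frac{d\mu(y)}{|x-y|},
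\]
where $\mu$ is a probability measure. For $\nu>0$ and $\lambda>-1$, set
\begin{equation}\label{e:Q}
Q_{\lambda,\nu,\mu}(u)=\int_{\R^3}\frac{|\sigma\cdot\nabla u|^2}{1+\lambda+\nu V_\mu}+(1-\lambda-\nu V_\mu)|u|^2\,dx,
\end{equation}
and define
\[
\lambda_1(\nu,\mu)=\sup\{\lambda\in(-1,1]:\ Q_{\lambda,\nu,\mu}\ge0\text{ on }C_c^\infty(\R^3,\C^2)\},\qquad
\lambda_1(\nu)=\inf_\mu\lambda_1(\nu,\mu),
\]
with $\sup\emptyset=-1$. Thus $\lambda_1(\nu,\mu)$ is the first min-max level of $D_0-\nu V_\mu$. If $\nu\mu$ has no atom of mass one or more and this level lies in $(-1,1)$, it is the lowest eigenvalue in the gap of the distinguished self-adjoint extension \cite{ELS1}. We use this fact only to interpret our results.

For Schr\"odinger operators, the energy is affine in $\mu$, so the point charge gives the lowest eigenvalue. This argument fails for \eqref{e:Q}, which is convex in $\mu$. Esteban, Lewin and S\'er\'e \cite{ELS2} introduced the critical charges
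\[
\nu_0=\sup\{\nu\le1:\ \lambda_1(\nu)>0\},\qquad \nu_1=\sup\{\nu\le1:\ \lambda_1(\nu)>-1\}.
\]
Using an inequality of Tix \cite{Tix}, they showed that
\begin{equation}\label{e:Tix}
0.906\approx\frac{2}{\pi/2+2/\pi}\le\nu_0\le\nu_1\le1 .
\end{equation}
They conjectured that the critical charges equal one and, more precisely, that $\lambda_1(\nu)=\sqrt{1-\nu^2}$ for all $\nu<1$ \cite{ELS2,ELS3}. We know of no improvement of \eqref{e:Tix}, and of no $\nu\in(0,1)$ for which the second statement had been proved.

In this work we settle the conjecture on the critical charges.

\begin{theorem}\label{t:main}
For every probability measure $\mu$ on $\R^3$, every $m\ge0$ and every $u\in C_c^\infty(\R^3,\C^2)$,
\begin{equation}\label{e:main}
\int_{\R^3}\frac{|\sigma\cdot\nabla u|^2}{m+V_\mu}\,dx+m\int_{\R^3}|u|^2\,dx\ge\int_{\R^3}V_\mu|u|^2\,dx .
\end{equation}
Consequently, $\lambda_1(\nu)\ge(1-\nu^2)/(1+\nu^2)$ for $0<\nu\le1$, and $\nu_0=\nu_1=1$.
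\end{theorem}

The case $m=0$ gives the sharp constant in the scale-invariant Hardy-type inequality of \cite{ELS2}. We also prove the finer conjecture on an interval ending at the critical charge. Smaller charges remain open.

\begin{theorem}\label{t:point}
If $0.997\le\nu<1$, then $\lambda_1(\nu)=\sqrt{1-\nu^2}$.
\end{theorem}

Finally, we measure what is gained when the charge cannot concentrate below a length $h$. Let $\mathcal M_h$ be the set of probability measures with $V_\mu\le1/h$. It contains every arrangement of uniformly charged spheres or balls of radius at least $2h$ and total charge one. Define
\[
\nu_h^*=\sup\{\nu>0:\ \lambda_1(\nu,\mu)\ge0\text{ for all }\mu\in\mathcal M_h\}.
\]

\begin{theorem}\label{t:smeared}
As $h\to0$,
\[
\nu_h^*=1+\frac{\pi^2}{8|\log h|^2}+O\left(\frac1{|\log h|^3}\right).
\]
\end{theorem}

Dirac operators with several Coulomb singularities have a long history, see for instance \cite{Nenciu,Klaus}. Multipolar Hardy inequalities for them, with remainders that depend on the distances between the poles, appear in \cite{BDE}. For a single spherical nucleus, square logarithmic corrections to the critical charge are classical in physics \cite{ZP}. The new part of Theorem~\ref{t:smeared} is the lower bound, which holds for all shapes and any number of nuclei.

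Our proofs follow the calibration strategy that Della Pietra, Fantuzzi, Ignat, Masiello, Paoli and Zuazua \cite{DFIMPZ} used for finite element approximations of the Hardy constant. One adds total derivatives with free multipliers and completes squares, so that the problem becomes a pointwise inequality for the multipliers. We calibrate an eigenfunction once for each point $y$ in the support of $\mu$, and then average over $y$. The weight is the geometric mean of the one-centre weights. With this choice, the multipliers can be selected so that the uncontrolled derivatives of the eigenfunction cancel in the average. The multiplier for Theorem~\ref{t:smeared} is the tangent of a logarithm and the test function is the sine of a logarithm, both adapted from \cite{DFIMPZ}.

Some other ingredients are also borrowed. Our one-centre estimate is a variant, with remainder terms, of weighted inequalities in \cite{Kato,ADV,CPV}. Its angular remainder is the twistor term familiar from the eigenvalue bounds of Friedrich \cite{Friedrich} and Hijazi \cite{Hijazi}. Products of powers of the distances to the poles were used for scalar Hardy inequalities in \cite{CZ}.

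Section~\ref{s:prelim} fixes the notation and reduces the theorems to statements about eigenfunctions. Theorems~\ref{t:main}, \ref{t:point} and~\ref{t:smeared} are proved in Sections~\ref{s:main}, \ref{s:point} and~\ref{s:smeared}. Section~\ref{s:open} lists open problems, and Appendix~\ref{s:app} contains the proof of the reduction.

\section{Dirac Operators and Charge Distributions}\label{s:prelim}

We use the standard matrices
\[
\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad
\Sigma_j=\begin{pmatrix}\sigma_j&0\\0&\sigma_j\end{pmatrix},
\]
and write $\alpha_v=\alpha\cdot v$ for $v\in\R^3$. The bracket $\ip{\cdot}{\cdot}$ is the \emph{real part} of the Hermitian product on $\C^4$. The matrices $\alpha_v$ and $i\beta\alpha_v$ are Hermitian with square $|v|^2$, and
\begin{equation}\label{e:clifford}
\ip{\eta}{i\alpha_v\eta}=0,\qquad \ip{\alpha_v\eta}{\alpha_{v'}\eta}=(v\cdot v')|\eta|^2 .
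\end{equation}
Integrals with no indicated domain are over $\R^3$.

Given a centre $y\in\R^3$, set
\[
r=|x-y|,\qquad s=\frac1r,\qquad n=\frac{x-y}{r}.
\]
We split a vector as $v=v_nn+v^T$ with $v_n=v\cdot n$, and similarly $\nabla=n\,\partial_r+\nabla^T$. Let $L=-i(x-y)\times\nabla$, $K=1+\Sigma\cdot L$ and $S=i\beta\alpha_n$. It is classical that $K$ is self-adjoint on $L^2(\mathbb S^2,\C^4)$, that $KS=-SK$, that $L^2=K(K-1)$, and that $\alpha_n\,\alpha\cdot\nabla^T=(1-K)/r$ (see \cite[Section~4.6]{Thaller}). In particular,
\begin{equation}\label{e:polar}
i\alpha_nD_0=\partial_r+\frac{1-K}{r}-S .
\end{equation}

Define $P(\eta)=2|\nabla^T\eta|^2-|\alpha\cdot\nabla^T\eta|^2$. If $e,e'$ are orthonormal vectors perpendicular to $n$, the parallelogram law gives
\begin{equation}\label{e:P}
P(\eta)=|\alpha_e\partial_e\eta-\alpha_{e'}\partial_{e'}\eta|^2=|2\partial_e\eta-\alpha_e\,\alpha\cdot\nabla^T\eta|^2 .
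\end{equation}
Since $2K(K-1)-(K-1)^2=K^2-1$, on each sphere centred at $y$ we have
\begin{equation}\label{e:sphere}
r^2\int_{\mathbb S^2}P(\eta)=\int_{\mathbb S^2}\ip{\eta}{(K^2-1)\eta}\ge0 .
\end{equation}

We call a probability measure $\mu$ \emph{smooth} if it has a density in $C_c^\infty(\R^3)$. For such a measure, $\E$ denotes integration in $y$ with respect to $\mu$, at fixed $x$. We set
\begin{gather*}
V=V_\mu=\E s,\qquad N=\E n,\qquad A=\E[sn],\qquad M=A-VN=\E[(s-V)n],\\
\tau^2=\E(s-V)^2=\E s^2-V^2,\qquad \kappa^2=\E|n-N|^2=1-|N|^2 ,
\end{gather*}
with $\tau,\kappa\ge0$. The fields $V,N,A,M$ are smooth and bounded, together with all their derivatives. The Cauchy--Schwarz inequality gives $|M|\le\tau\kappa$, and differentiation gives
\begin{equation}\label{e:div}
\dive N=2V,\qquad \dive A=\E s^2,\qquad -\nabla V=\E[s^2n]=V^2N+2VM+\E[(s-V)^2n].
\end{equation}

The following reduction is proved by standard arguments in Appendix~\ref{s:app}.

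\begin{lemma}\label{l:reduction}
Let $\mu'$ be a probability measure, $\nu>0$ and $0\le\lambda<1$. Suppose that $Q_{\lambda,\nu,\mu'}(u)<0$ for some $u\in C_c^\infty(\R^3,\C^2)$. Then there are a smooth probability measure $\mu$ with $\sup V_\mu\le2\sup V_{\mu'}$, a number $t\in(0,\nu)$ and a Schwartz function $\Psi\ne0$ such that
\[
D_0\Psi=(\lambda+tV_\mu)\Psi .
\]
\end{lemma}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

All three theorems rest on one integral inequality for eigenfunctions. Fix $\nu\in[0.99,1]$ and let $\gamma=\sqrt{1-\nu^2}$, so that $0\le\gamma<0.15$. We need four functions of $s=1/r$:
\[
b=\gamma+\nu s,\qquad c=\nu+(1-\gamma)s,\qquad k=\frac{\nu s^2}{b},\qquad p=\frac{\gamma s}{b}.
\]
For $\nu<1$, the ground state $\Psi_0$ of the point charge $\nu\delta_y$ satisfies $D_0\Psi_0=b\Psi_0$ and $(\partial_r+c)\Psi_0=0$, which explains the first two. The functions $k$ and $p$ are nonnegative and nondecreasing in $s$, and
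\begin{equation}\label{e:kp}
k+p=s,\qquad p\le\frac\gamma\nu,\qquad c-k=\nu+p-\gamma s,\qquad \nabla\log b=-kn .
\end{equation}
For a smooth probability measure $\mu$, we define
\[
G=\exp(-\E\log b),\qquad g=\nabla\log G=\E[kn],\qquad z=kn-g,\qquad w=n-N .
\]
The weight $G$ is smooth and positive, and it grows at most linearly. The vectors $z$ and $w$ depend on both $x$ and $y$, and $\E z=\E w=0$.

\begin{proposition}\label{p:key}
Let $q$ be a bounded real function and let $\Psi$ be a Schwartz function with $D_0\Psi=q\Psi$. Let $\theta=\theta_0(x)+\theta_1(x)s$, where $\theta_0$ and $\theta_1$ are bounded real $C^1$ functions with bounded gradients, and set $\Theta=\E[\theta n]$. Then
\begin{equation}\label{e:key}
\int G|\Psi|^2\left[q^2-(\gamma+\nu V)^2\right]dx\ge\int G|\Psi|^2\left(\mathcal R+\mathcal N_\theta\right)dx,
\end{equation}
where
\begin{align*}
\mathcal R&=\nu^2\tau^2+\tfrac15\kappa^2-\tfrac12\tau\kappa-\gamma\left(\E s^2-|A|^2\right),\\
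\mathcal N_\theta&=\E\left[2\theta\left(c-k-\tfrac25w_n\right)-\theta^2\right]+g\cdot\Theta-\dive\Theta .
\end{align*}
\end{proposition}

We prove this in Sections~\ref{ss:one} and~\ref{ss:average}, and deduce Theorem~\ref{t:main} in Section~\ref{ss:conclusion}.

\subsection{Calibration around one centre}\label{ss:one}

Throughout this subsection the centre $y$ is fixed. We proceed in three steps. The first is a weighted inequality whose remainder consists of two squares.

\begin{lemma}[One-centre inequality]\label{l:one}
Let $\eta$ be smooth away from $y$, and let $\eta$ and $\nabla\eta$ decay rapidly at infinity. Suppose that $|\eta|+r|\nabla\eta|=O(r^{-1/2})$ as $r\to0$. Then
\[
\int\frac{|D_0\eta|^2}{b}\,dx\ge\int b|\eta|^2+\frac1b\left(|(\partial_r+c)\eta|^2+\frac12P(\eta)\right)dx .
\]
\end{lemma}

\begin{proof}
Set $\Phi=r\eta$, $a=\gamma/r-\nu$ and $H=K/r+S$. By \eqref{e:polar} and the identity $c=1/r-a$,
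\[
r|D_0\eta|=|\Phi'-H\Phi|,\qquad r(\partial_r+c)\eta=\Phi'-a\Phi,
\]
where a prime denotes $\partial_r$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the real inner product and the norm of $L^2(\mathbb S^2,\C^4)$. Expanding the squares and integrating by parts in $r$, we find
\[
\int_0^\infty\frac{\|\Phi'-H\Phi\|^2-\|\Phi'-a\Phi\|^2}{b}\,dr
=\int_0^\infty\left(\Phi,\left[\frac{H^2-a^2}{b}+\Big(\frac{H-a}{b}\Big)'\right]\Phi\right)dr .
\]
There is no boundary term at $r=0$, because $\Phi$ and $K\Phi$ are $O(r^{1/2})$. Since $K$ and $S$ anticommute and $a^2+b^2=1+r^{-2}$,
\[
H^2-a^2=b^2+\frac{K^2-1}{r^2},\qquad
\Big(\frac{H-a}{b}\Big)'=\Big(\frac{K-\gamma+r(S+\nu)}{\nu+\gamma r}\Big)'=\frac{1+\nu S-\gamma K}{r^2b^2}.
\]
The operator $T=\gamma K-\nu S$ satisfies $1-T\ge\frac12(1-T^2)=-\frac12\gamma^2(K^2-1)$. The operator in square brackets is therefore at least
\[
b+\left(1-\frac{\gamma^2}{2b}\right)\frac{K^2-1}{r^2b}.
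\]
We conclude using $\gamma^2/b\le1$ and \eqref{e:sphere}.
\end{proof}

The second step bounds the remainder from below in terms of a free vector $\xi$.

\begin{lemma}[Completion of squares]\label{l:squares}
At any point $x\neq y$ and for any $\xi\in\R^3$,
\[
|(\partial_r+c)\eta|^2+\frac12P(\eta)\ge\xi\cdot\nabla|\eta|^2-\ip{\alpha\cdot\nabla\eta}{\alpha_{\xi^T}\eta}+\left(2c\,\xi_n-\xi_n^2-\frac34|\xi^T|^2\right)|\eta|^2 .
\]
\end{lemma}

\begin{proof}
Let $v=\frac12\xi^T$ and $Y=(\xi_n-\alpha_n\alpha_v)\eta$. By \eqref{e:clifford}, $\ip{\eta}{\alpha_n\alpha_v\eta}=0$ and $|Y|^2=(\xi_n^2+|v|^2)|\eta|^2$. The inequality $|X|^2\ge2\ip XY-|Y|^2$ gives
\[
|(\partial_r+c)\eta|^2\ge\xi_n\partial_r|\eta|^2-2\ip{\alpha_n\partial_r\eta}{\alpha_v\eta}+(2c\,\xi_n-\xi_n^2-|v|^2)|\eta|^2 .
\]
Next, write $v=|v|e$ with $e$ a unit vector perpendicular to $n$. Use \eqref{e:P} and the inequality $\frac12|X|^2\ge2\ip{X}{|v|\eta}-2|v|^2|\eta|^2$ to get
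\[
\frac12P(\eta)\ge2v\cdot\nabla|\eta|^2-2\ip{\alpha\cdot\nabla^T\eta}{\alpha_v\eta}-2|v|^2|\eta|^2 .
\]
The sum of the two inequalities is the claim.
\end{proof}

The third step applies these lemmas to the eigenfunction. Set $\rho=|\Psi|^2$, and define the vector field $J$ by $J_j=\ip{\Psi}{i\beta\alpha_j\Psi}$. It does not depend on $y$, and $|J|\le\rho$.

\begin{lemma}[Localization]\label{l:local}
Let $\zeta$ be a vector field with $|\zeta|=O(1+s)$, and set $\xi=\frac12z+\zeta$. Then
\begin{multline*}
\int G\rho\,(q^2-b^2)\,dx\ge\int G\left(\xi\cdot\nabla\rho-\xi^T\cdot J\right)dx\\
+\int G\rho\left[c\,(z_n+2\zeta_n)-|z+\zeta|^2-\tfrac15|\zeta^T|^2\right]dx .
\end{multline*}
\end{lemma}

\begin{proof}
Let $f=(Gb)^{1/2}$, so that $\nabla\log f=-\frac12z$. The function $\eta=f\Psi$ satisfies the assumptions of Lemma~\ref{l:one}. The equation for $\Psi$ gives
\[
D_0\eta=f\left(q+\tfrac i2\alpha_z\right)\Psi,\qquad
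\alpha\cdot\nabla\eta=f\left(iq-i\beta-\tfrac12\alpha_z\right)\Psi .
\]
By \eqref{e:clifford}, and because $q$ is real,
\[
|D_0\eta|^2=f^2\left(q^2+\tfrac14|z|^2\right)\rho,\qquad
\ip{\alpha\cdot\nabla\eta}{\alpha_{\xi^T}\eta}=f^2\left(\xi^T\cdot J-\tfrac12\rho\,\xi^T\cdot z\right).
\]
Also, $\nabla|\eta|^2=f^2(\nabla\rho-\rho z)$ and $f^2/b=G$. Lemmas~\ref{l:one} and~\ref{l:squares} now give the stated inequality, with the square bracket replaced by
\[
2c\,\xi_n-\left(\xi_n+\tfrac12z_n\right)^2-\left(\tfrac34|\xi^T|^2+\tfrac12\xi^T\cdot z^T+\tfrac14|z^T|^2\right).
\]
We have $2\xi_n=z_n+2\zeta_n$ and $\xi_n+\frac12z_n=z_n+\zeta_n$. The last parenthesis equals
\[
|z^T+\zeta^T|^2+\tfrac15|\zeta^T|^2-\tfrac5{16}\left|z^T+\tfrac65\zeta^T\right|^2 .
\]
Discarding the last square proves the lemma.
\end{proof}

\subsection{Averaging over the centres}\label{ss:average}

We now prove Proposition~\ref{p:key}. In Lemma~\ref{l:local} we choose
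\[
\zeta=\tfrac25w+\theta n,
\]
and we integrate in $y$ with respect to $\mu$. Every integrand is bounded by $(1+s)^2$ times a rapidly decaying function of $x$, so Fubini's theorem applies.

Since $\E z=\E w=0$, we have
\[
\E\xi=\Theta,\qquad \E\xi^T=-\E\left[\left(\tfrac12z_n+\tfrac25w_n\right)n\right].
\]
The only term containing a derivative of $\Psi$ thus becomes
\[
\int G\,\Theta\cdot\nabla\rho\,dx=-\int G\rho\,(\dive\Theta+g\cdot\Theta)\,dx .
\]
The terms of the square bracket that contain $\theta$ average to
\[
\E\left[2\theta\left(c-z_n-\tfrac25w_n\right)-\theta^2\right]=\E\left[2\theta\left(c-k-\tfrac25w_n\right)-\theta^2\right]+2g\cdot\Theta .
\]
Together, these two contributions give $\mathcal N_\theta$. Using also $\E b^2=(\gamma+\nu V)^2+\nu^2\tau^2$, $|J|\le\rho$ and $|w^T|\le|w|$, we arrive at
\begin{equation}\label{e:averaged}
\int G\rho\left[q^2-(\gamma+\nu V)^2\right]dx\ge\int G\rho\left(\nu^2\tau^2+I_1+I_2-I_3+\mathcal N_\theta\right)dx,
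\end{equation}
where
\[
I_1=\E\left[cz_n-|z|^2\right],\quad
I_2=\tfrac45\E\left[cw_n-z\cdot w\right]-\tfrac{24}{125}\kappa^2,\quad
I_3=\left|\E\left[\left(\tfrac12z_n+\tfrac25w_n\right)n\right]\right| .
\]

We estimate these three quantities in turn. Observe first that $w_n=1-n\cdot N\ge0$ and $\E w_n=\kappa^2$, and that
\[
m_0:=\E[kw_n]=\E z_n=\E[z\cdot w]\ge0 .
\]

For functions $F_1,F_2$ of $s$, let $[F_1,F_2]=\E[F_1F_2]-\E[F_1n]\cdot\E[F_2n]$. If both are nonnegative and nondecreasing, Chebyshev's inequality gives
\[
[F_1,F_2]\ge\E[F_1F_2]-\E F_1\,\E F_2\ge0 .
\]
Since $\E|z|^2=\E[kz_n]$ and $\E[F_1z_n]=[F_1,k]$, we deduce from \eqref{e:kp} that
\[
I_1=\nu m_0+[p,k]-\gamma[s,s]+\gamma[s,p]\ge\nu m_0-\gamma\left(\E s^2-|A|^2\right).
\]

Next, \eqref{e:kp} implies $c-k\ge\nu-\gamma k$. Therefore
\[
I_2=\tfrac45\E[(c-k)w_n]-\tfrac{24}{125}\kappa^2\ge\left(\tfrac45\nu-\tfrac{24}{125}\right)\kappa^2-\tfrac45\gamma m_0 .
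\]

Finally, write $z_n=(k-\E k)+(\E k-g\cdot n)$. The second summand is nonnegative and has mean $m_0$. For the first, note that $k$ is a $1$-Lipschitz function of $s$, so its variance is at most $\tau^2$. Hence $|\E[(k-\E k)n]|=|\E[(k-\E k)w]|\le\tau\kappa$, and
\[
I_3\le\tfrac12\tau\kappa+\tfrac12m_0+\tfrac25\kappa^2 .
\]

For $\nu\ge0.99$ we have $\nu-\frac45\gamma-\frac12\ge0$ and $\frac45\nu-\frac{24}{125}-\frac25\ge\frac15$. It follows that $\nu^2\tau^2+I_1+I_2-I_3\ge\mathcal R$, so \eqref{e:averaged} implies \eqref{e:key}. \qed

\subsection{Conclusion of the proof}\label{ss:conclusion}

Suppose that \eqref{e:main} fails for $m=1$ and some probability measure. Lemma~\ref{l:reduction} provides a smooth probability measure, a number $t\in(0,1)$ and $\Psi\ne0$ with $D_0\Psi=tV\Psi$. Apply Proposition~\ref{p:key} with $\nu=1$, $\gamma=0$ and $\theta=0$ to obtain
\[
(t^2-1)\int G|\Psi|^2V^2\,dx\ge\int G|\Psi|^2\left(\tau^2-\tfrac12\tau\kappa+\tfrac15\kappa^2\right)dx .
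\]
The left-hand side is negative and the right-hand side is nonnegative, a contradiction. This proves \eqref{e:main} for $m=1$. The case $m>0$ follows by dilating $u$ and $\mu$, and the case $m=0$ by letting $m\to0$.

Now let $0<\nu\le1$, $\lambda=(1-\nu^2)/(1+\nu^2)$ and $m=\nu(1+\lambda)$. Then $(1+\lambda+\nu V_\mu)^{-1}\ge\nu(m+V_\mu)^{-1}$, so \eqref{e:main} yields
\[
Q_{\lambda,\nu,\mu}(u)\ge(1-\lambda-\nu m)\int|u|^2\,dx=0 .
\]
Thus $\lambda_1(\nu)\ge\lambda$. This number is positive for $\nu<1$, so $\nu_0=\nu_1=1$. \qed

\section{Proof of Theorem~\ref{t:point}}\label{s:point}

When $\gamma>0$, the function $\mathcal R$ can be negative. We compensate for this with the multiplier $\theta$, using the following estimate.

\begin{lemma}\label{l:M}
For every smooth probability measure,
\[
2(A\cdot M-\dive M)-\left(\E s^2-|A|^2\right)\ge V^2\kappa^2-5\tau^2 .
\]
\end{lemma}

\begin{proof}
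Since $M=A-VN$ and $|N|\le1$, the identities \eqref{e:div} give
\[
\dive M=\E s^2-2V^2-N\cdot\nabla V\le2\tau^2-V^2\kappa^2+2VN\cdot M .
\]
Moreover, $A\cdot M\ge VN\cdot M$ and $\E s^2-|A|^2\le\tau^2+V^2\kappa^2-2VN\cdot M$. When we combine these three bounds, the terms $VN\cdot M$ cancel.
\end{proof}

Let $0.997\le\nu<1$, so that $\gamma\le0.0775$. The point charge gives $\lambda_1(\nu)\le\gamma$ by \cite{DES}. If $\lambda_1(\nu)<\gamma$, Lemma~\ref{l:reduction} provides a smooth probability measure, a number $t\in(0,\nu)$ and $\Psi\neq0$ with $D_0\Psi=(\gamma+tV)\Psi$. The left-hand side of \eqref{e:key} is then negative. It therefore suffices to find $\theta$ with $\mathcal R+\mathcal N_\theta\ge0$.

We take $\theta=2\gamma(s-V)$, so $\Theta=2\gamma M$ and $\E\theta^2=4\gamma^2\tau^2$. We have $\E[(s-V)p]\ge0$ by Chebyshev's inequality, and $\E[(s-V)w_n]=-N\cdot M$. Hence, by \eqref{e:kp},
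\[
\E\left[2\theta\left(c-k-\tfrac25w_n\right)\right]\ge-4\gamma^2\tau^2-\tfrac85\gamma\tau\kappa .
\]
Also, $|g-A|=|\E[pn]|\le\gamma/\nu$, so
\[
g\cdot\Theta-\dive\Theta\ge2\gamma(A\cdot M-\dive M)-\frac{2\gamma^2}{\nu}\tau\kappa .
\]
Adding $\mathcal R$ and using Lemma~\ref{l:M}, we obtain
\begin{align*}
\mathcal R+\mathcal N_\theta&\ge(1-5\gamma-9\gamma^2)\tau^2-\left(\frac12+\frac85\gamma+\frac{2\gamma^2}\nu\right)\tau\kappa+\frac15\kappa^2\\
&\ge0.55\,\tau^2-0.64\,\tau\kappa+0.2\,\kappa^2 .
\end{align*}
This is nonnegative because $0.64^2<4\cdot0.55\cdot0.2$. \qed

\section{Proof of Theorem~\ref{t:smeared}}\label{s:smeared}

We will show that, for $h<e^{-5}$,
\begin{equation}\label{e:twosided}
1+\frac{\pi^2}{4(|\log h|+27)^2}\le(\nu_h^*)^2\le1+\frac{\pi^2}{4|\log h|\,(|\log h|-5)} .
\end{equation}
The expansion in Theorem~\ref{t:smeared} follows by taking square roots.

\subsection{Proof of the lower bound}

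We use Proposition~\ref{p:key} with $\nu=1$ and a multiplier that depends on the potential. This reduces the problem to a Riccati inequality.

\begin{lemma}\label{l:riccati}
Let $\nu=1$. Let $\varphi$ be a smooth function on $[0,\sup V]$ such that $0\le4v\varphi'(v)\le\varphi(v)\le\frac1{20}$. Then $\theta=\varphi(V)(3s-2V)$ satisfies
\[
\mathcal R+\mathcal N_\theta\ge V^2\left(V\varphi'(V)-\varphi(V)^2+\frac{\varphi(V)}V\right).
\]
\end{lemma}

\begin{proof}
We omit the argument $V$ of $\varphi$ and $\varphi'$. Here $\gamma=0$, $c-k=1$ and $g=A$. Moreover, $\Theta=\varphi B$ with $B=A+2M=VN+3M=3A-2VN$. Since $3s-2V=V+3(s-V)$, we have $\E\theta^2=\varphi^2(V^2+9\tau^2)$ and
\[
\E\left[2\theta\left(1-\tfrac25w_n\right)\right]=2\varphi V-\tfrac45\varphi\left(V\kappa^2-3N\cdot M\right)\ge\varphi V-\tfrac{12}5\varphi\,\tau\kappa .
\]
Next,
\[
g\cdot\Theta-\dive\Theta=\varphi\,(A\cdot B-\dive B)-\varphi'\,\nabla V\cdot B ,
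\]
and $A\cdot B-\dive B\ge V^2\kappa^2-5\tau^2$ by \eqref{e:div} and Lemma~\ref{l:M}. From \eqref{e:div} and $|B|\le5V$ we also get
\begin{align*}
-\frac{\nabla V\cdot B}{V}&\ge(VN+2M)\cdot(VN+3M)-5\tau^2\\
&\ge V^2-V^2\kappa^2-5V\kappa\tau-5\tau^2\ge V^2-4V^2\kappa^2-8\tau^2 .
\end{align*}
Because $0\le4V\varphi'\le\varphi$, it follows that $g\cdot\Theta-\dive\Theta\ge V^3\varphi'-7\varphi\tau^2$. Altogether,
\[
\mathcal R+\mathcal N_\theta\ge V^3\varphi'-\varphi^2V^2+\varphi V+\left[(1-7\varphi-9\varphi^2)\tau^2-\left(\tfrac12+\tfrac{12}5\varphi\right)\tau\kappa+\tfrac15\kappa^2\right].
\]
For $\varphi\le\frac1{20}$, the bracket is at least $0.62\,\tau^2-0.62\,\tau\kappa+0.2\,\kappa^2\ge0$.
\end{proof}

Now set
\[
\delta=\frac{\pi}{2(|\log h|+27)},\qquad \varphi(v)=\delta\tan\big(5\delta+\delta\log(1+v)\big),\qquad 0\le v\le\frac2h .
\]
On this interval $\log(1+v)\le|\log h|+2$, so the argument of the tangent lies in $[5\delta,\frac\pi2-20\delta]$. Hence $5\delta^2\le\varphi\le\delta\cot(20\delta)\le\frac1{20}$, and
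\[
v\varphi'=\frac{v}{1+v}\,(\delta^2+\varphi^2),\qquad \delta^2+\varphi^2\le\frac\varphi5+\frac\varphi{20}=\frac\varphi4 .
\]
The assumptions of Lemma~\ref{l:riccati} therefore hold whenever $\sup V\le2/h$. For $v>0$ we also have
\[
v\varphi'-\varphi^2+\frac\varphi v\ge\left(\frac v{1+v}+\frac4v\right)(\delta^2+\varphi^2)-\varphi^2\ge\delta^2 .
\]

Suppose that $Q_{0,\nu',\mu'}$ takes a negative value for some $\mu'\in\mathcal M_h$ and $\nu'=\sqrt{1+\delta^2}$. Lemma~\ref{l:reduction} provides a smooth probability measure with $V\le2/h$, a number $t\in(0,\nu')$ and $\Psi\neq0$ with $D_0\Psi=tV\Psi$. Proposition~\ref{p:key} and Lemma~\ref{l:riccati} give
\[
(t^2-1-\delta^2)\int G|\Psi|^2V^2\,dx\ge0,
\]
which is impossible. This proves the lower bound in \eqref{e:twosided}.

\subsection{Proof of the upper bound}

Let $\mu$ be the uniform probability measure on the sphere $|x|=h$, and write $r=|x|$. Then $V_\mu=1/\max(r,h)$, so $\mu\in\mathcal M_h$. Let $\nu>1$, $m=1/\nu$ and $\ell=|\log h|$. For a constant unit spinor $u_0$, consider
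\[
u=\frac{e^{-mr}}{r}\,v(r)\,u_0,\qquad
v(r)=\begin{cases}0,&r\le h,\\ \sin\left(\dfrac{\pi\log(r/h)}{2\ell}\right),&h<r<1,\\ 1,&r\ge1 .\end{cases}
\]
This function belongs to $H^1$, on which $Q_{0,\nu,\mu}$ is continuous. Since $u$ is radial and vanishes for $r\le h$,
\[
\nu\,Q_{0,\nu,\mu}(u)=\int\frac{|\partial_ru|^2}{m+1/r}+\left(m-\frac1r\right)|u|^2-(\nu^2-1)\left(\frac1r-m\right)|u|^2\,dx .
\]
The function $F=e^{-mr}/r$ solves $\dive\big((m+1/r)^{-1}\nabla F\big)=(m-1/r)F$ away from the origin. An integration by parts therefore gives
\[
\frac{\nu}{4\pi}Q_{0,\nu,\mu}(u)=\int_0^\infty e^{-2mr}\left[\frac{r\,|v'|^2}{1+mr}-(\nu^2-1)\left(\frac1r-m\right)v^2\right]dr .
\]
We have $\int_0^\infty r|v'|^2\,dr=\pi^2/(8\ell)$ and $m\int_0^\infty e^{-2mr}v^2\,dr\le\frac12$, while
\[
\int_0^\infty e^{-2mr}\,\frac{v^2}{r}\,dr\ge\int_h^1(1-2r)\,\frac{v^2}r\,dr\ge\frac\ell2-2 .
\]
Thus
\[
\frac{\nu}{4\pi}Q_{0,\nu,\mu}(u)\le\frac{\pi^2}{8\ell}-(\nu^2-1)\,\frac{\ell-5}{2}.
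\]
If $\nu^2-1>\pi^2/(4\ell(\ell-5))$, this is negative. Since $Q_{\lambda,\nu,\mu}(u)$ is continuous and decreasing in $\lambda$, it follows that $\lambda_1(\nu,\mu)<0$. This proves the upper bound in \eqref{e:twosided}. \qed

\section{Open problems}\label{s:open}

The following questions are left unanswered.

\begin{enumerate}
\item Prove that $\lambda_1(\nu)=\sqrt{1-\nu^2}$ for $0<\nu<0.997$. We did not optimize the threshold in Theorem~\ref{t:point}. However, the errors produced by the weight $G$ grow with $\gamma$, and we expect that small charges need a different localization.

\item Find the analogue of Theorem~\ref{t:smeared} for the charge at which the eigenvalue reaches $-1$. The behaviour of spherical nuclei suggests that $\pi^2/8$ should be replaced with $\pi^2/2$.

\item Determine the critical charge for the two-dimensional Dirac operator with potential $\mu*|x|^{-1}$. Our averaging uses the identity $\dive A=\E s^2$, which is specific to three dimensions.
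\end{enumerate}

\appendix
\section{Proof of Lemma~\ref{l:reduction}}\label{s:app}

We first make the measure smooth. Restrict $\mu'$ to a large ball of measure at least $\frac12$, normalize it, and convolve it with a mollifier. The resulting smooth probability measures $\mu$ satisfy $\sup V_\mu\le2\sup V_{\mu'}$, and their potentials approximate $V_{\mu'}$ in $L^1_{\rm loc}$. For fixed $u$, the expression \eqref{e:Q} is continuous under this convergence. We can therefore choose $\mu$ such that $Q_{\lambda,\nu,\mu}(u)<0$.

Next, we lower the charge until $\lambda$ becomes an eigenvalue. The potential $V=V_\mu$ is bounded and tends to zero at infinity, and $\|\sigma\cdot\nabla u\|_2=\|\nabla u\|_2$. Hence the forms $Q_t=Q_{\lambda,t,\mu}$ are closed on $H^1(\R^3,\C^2)$, and the function
\[
e(t)=\inf\{Q_t(u):\ u\in H^1,\ \|u\|_2=1\}
\]
is continuous on $[0,\nu]$. Since $e(0)=1-\lambda>0$ and $e(\nu)<0$, there is $t\in(0,\nu)$ with $e(t)=0$.

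A minimizing sequence $u_j$ for $e(t)$ is bounded in $H^1$, so a subsequence converges weakly to some $u$. Along it, $t\int V|u_j|^2\to t\int V|u|^2$, and this limit is at least $1-\lambda$. Thus $u\ne0$. By weak lower semicontinuity $Q_t(u)\le0$, so $u$ minimizes the nonnegative form $Q_t$. Set
\[
\chi=\frac{-i\sigma\cdot\nabla u}{1+\lambda+tV},\qquad \Psi=\begin{pmatrix}u\\ \chi\end{pmatrix}.
\]
The Euler--Lagrange equation reads $-i\sigma\cdot\nabla\chi=(\lambda+tV-1)u$. Therefore $D_0\Psi=(\lambda+tV)\Psi$.

It remains to prove regularity and decay. All derivatives of $V$ are bounded, so $\Psi\in H^j$ for every $j$. Let $\varepsilon=(1-\lambda)/2$ and $F=\min(\varepsilon|x|,R)$ with $R>0$. Then
\[
2\varepsilon\|e^F\Psi\|_2\le\|(D_0-\lambda)e^F\Psi\|_2\le\|(tV+\varepsilon)e^F\Psi\|_2 .
\]
Since $tV\le\varepsilon/2$ outside a ball, $\|e^F\Psi\|_2$ is bounded independently of $R$. Hence $e^{\varepsilon|x|}\Psi\in L^2$, and interpolation with the $H^j$ bounds shows that $\Psi$ is a Schwartz function. \qed

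\begin{thebibliography}{99}

\bibitem{ADV} N. Arrizabalaga, J. Duoandikoetxea and L. Vega, Self-adjoint extensions of Dirac operators with Coulomb type singularity, \emph{J. Math. Phys.} 54 (2013), 041504.

\bibitem{BDE} R. Bosi, J. Dolbeault and M. J. Esteban, Estimates for the optimal constants in multipolar Hardy inequalities for Schr\"odinger and Dirac operators, \emph{Commun. Pure Appl. Anal.} 7 (2008), 533--562.

\bibitem{CPV} B. Cassano, F. Pizzichillo and L. Vega, A Hardy-type inequality and some spectral characterizations for the Dirac--Coulomb operator, \emph{Rev. Mat. Complut.} 33 (2020), 1--18.

\bibitem{CZ} C. Cazacu and E. Zuazua, Improved multipolar Hardy inequalities, in \emph{Studies in Phase Space Analysis with Applications to PDEs}, Birkh\"auser, 2013.

\bibitem{DFIMPZ} F. Della Pietra, G. Fantuzzi, L. I. Ignat, A. L. Masiello, G. Paoli and E. Zuazua, Finite element approximation of the Hardy constant, arXiv:2308.01580.

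\bibitem{DELV} J. Dolbeault, M. J. Esteban, M. Loss and L. Vega, An analytical proof of Hardy-like inequalities related to the Dirac operator, \emph{J. Funct. Anal.} 216 (2004), 1--21.

\bibitem{DES} J. Dolbeault, M. J. Esteban and \'E. S\'er\'e, On the eigenvalues of operators with gaps. Application to Dirac operators, \emph{J. Funct. Anal.} 174 (2000), 208--226.

\bibitem{ELS1} M. J. Esteban, M. Lewin and \'E. S\'er\'e, Dirac--Coulomb operators with general charge distribution I. Distinguished extension and min-max formulas, \emph{Ann. H. Lebesgue} 4 (2021), 1421--1456.

\bibitem{ELS2} M. J. Esteban, M. Lewin and \'E. S\'er\'e, Dirac--Coulomb operators with general charge distribution II. The lowest eigenvalue, \emph{Proc. London Math. Soc.} 123 (2021), 345--383.

\bibitem{ELS3} M. J. Esteban, M. Lewin and \'E. S\'er\'e, Which nuclear shape generates the strongest attraction on a relativistic electron? An open problem in relativistic quantum mechanics, in \emph{Mathematics Going Forward}, Lecture Notes in Math. 2313, Springer, 2023.

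\bibitem{Friedrich} T. Friedrich, Der erste Eigenwert des Dirac-Operators einer kompakten Riemannschen Mannigfaltigkeit nichtnegativer Skalarkr\"ummung, \emph{Math. Nachr.} 97 (1980), 117--146.

\bibitem{Hijazi} O. Hijazi, A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors, \emph{Comm. Math. Phys.} 104 (1986), 151--162.

\bibitem{Kato} T. Kato, Holomorphic families of Dirac operators, \emph{Math. Z.} 183 (1983), 399--406.

\bibitem{Klaus} M. Klaus, Dirac operators with several Coulomb singularities, \emph{Helv. Phys. Acta} 53 (1980), 463--482.

\bibitem{Nenciu} G. Nenciu, Distinguished self-adjoint extension for Dirac operator with potential dominated by multicenter Coulomb potentials, \emph{Helv. Phys. Acta} 50 (1977), 1--3.

\bibitem{Thaller} B. Thaller, \emph{The Dirac Equation}, Springer, 1992.

\bibitem{Tix} C. Tix, Strict positivity of a relativistic Hamiltonian due to Brown and Ravenhall, \emph{Bull. London Math. Soc.} 30 (1998), 283--290.

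\bibitem{ZP} Ya. B. Zel'dovich and V. S. Popov, Electronic structure of superheavy atoms, \emph{Sov. Phys. Usp.} 14 (1972), 673--694.

\end{thebibliography}

\end{document}
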